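\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\B}{\mathbf{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{df}[thm]{Definition}

\title[Manifold structure of the singular set]{On the manifold structure of the singular set of stable harmonic maps into spheres}
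\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lin and Wang showed that the singular set of a stable stationary harmonic map from a five-dimensional domain into $\Sph^3$ consists of points and curves. We prove that the curves never cross, so that the whole singular set is a disjoint union of a discrete set and a one-dimensional topological manifold. The proof rests on an entropy inequality for the singular rays of a tangent map. We also show that, up to isometries, $x/|x|$ is the only non-constant stable tangent map from $\R^5$ into $\Sph^4$ and from $\R^6$ into $\Sph^5$. It follows that for these two targets, and in every dimension of the domain, the singular set is a H\"older manifold near its top-dimensional part. All results apply to energy minimizers.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Singularities of harmonic maps into spheres}

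The basic singular harmonic map into $\Sph^k$ is the \emph{hedgehog}
\begin{equation}
\label{eq:hedgehog}
\R^{k+1} \times \R^{n-k-1} \ni (x,y) \longmapsto x/|x| \in \Sph^k ,
\end{equation}
which minimizes the energy for every $k \ge 2$ \cite{BCL,Lin}. For $2 \le k \le 6$, no minimizer into $\Sph^k$ has a singular set of larger dimension. This is due to Schoen and Uhlenbeck \cite{SU82,SU84}, Lin and Wang \cite{LW}, and Li \cite{Li1}. For $3 \le k \le 6$ the same bound holds in the wider class of stable stationary maps.

One would like to know whether a general singular set also resembles that of \eqref{eq:hedgehog} topologically. The rectifiability theorems of Simon \cite{Sim95} and of Naber and Valtorta \cite{NV} do not decide this, because a rectifiable set may have both gaps and junctions. Gaps can sometimes be ruled out by a degree argument. Junctions are compatible with the degree, and for some targets they do occur.

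\begin{ex}
\label{ex:product}
For $x \in \R^5$ put $x' = (x_1,x_2,x_3,x_4)$ and $x'' = (x_2,x_3,x_4,x_5)$. The map $(x'/|x'|, x''/|x''|)$ into $\Sph^3 \times \Sph^3$ is a minimizer, since both of its components are. Its singular set is a pair of lines crossing at the origin.
\end{ex}

Accordingly, the classical structure theorem allows crossings.

\begin{thm}[Hardt--Lin \cite{HL}, Lin--Wang \cite{LW}]
\label{thm:known}
Let $u$ be an energy minimizer from $\B^4$ into $\Sph^2$, or a stable stationary map from $\B^5$ into $\Sph^3$. Then $\sing u$ locally consists of finitely many points and finitely many H\"older curves, which may cross at finitely many points.
\end{thm}

Mi\'skiewicz \cite{Mis} carried the method over to the top-dimensional part of the singular set in domains of any dimension, for $\Sph^2$ and for a class of codimension three singularities in general targets.

For spheres, these results depend on the fact that $x/|x|$ is the only tangent map from $\R^{k+1}$ into $\Sph^k$. This was proved for $k=2$ by Brezis, Coron and Lieb \cite{BCL} and for $k=3$ by Nakajima \cite{Nak}. For $k = 4,5,6$, Li \cite{Li2} recently obtained it for the tangent maps of solutions with \emph{generic} boundary data. Gianocca, Guerra and Ziener \cite{GGZ} classified the minimizing tangent maps from $\R^3$ and $\R^4$ into $\mathbb{CP}^m$ that have an isolated singularity. None of these theorems applies at a crossing, where the tangent map is singular along several rays.

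\subsection*{Main results}

Our first result removes the crossings from the theorem of Lin and Wang. Throughout, $\Omega \subseteq \R^n$ is open. The definitions are recalled in Section~\ref{sec:prelim}.

\begin{thm}
\label{thm:no-crossing}
Let $\Omega \subseteq \R^5$ and let $u \colon \Omega \to \Sph^3$ be a stable stationary harmonic map. Then $\sing u$ is the disjoint union of a discrete set and a one-dimensional topological manifold without boundary, both closed in $\Omega$.
\end{thm}

There is no exceptional set in this statement, and no assumption on the energy density. It comes from the following restriction on tangent maps. We call a $0$-homogeneous stable stationary map a \emph{stable cone}.

\begin{thm}
\label{thm:rays}
A stable cone $\varphi \colon \R^5 \to \Sph^3$ has either no singular rays or exactly two.
\end{thm}

The second result extends the classification of Brezis--Coron--Lieb and Nakajima to the next two spheres, with no genericity assumption. The known case $k=3$ is included because the proof covers it.

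\begin{thm}
\label{thm:classification}
Let $k \in \{3,4,5\}$. Every non-constant stable cone $\varphi \colon \R^{k+1} \to \Sph^k$ has the form $\varphi(x) = Rx/|x|$ with $R \in O(k+1)$.
\end{thm}

This adds $\Sph^4$ and $\Sph^5$ to the targets for which a description like Theorem~\ref{thm:known} is available.

\begin{cor}
\label{cor:structure}
Let $k \in \{3,4,5\}$, $n \ge k+2$ and $0 < \gamma < 1$, and let $u \colon \Omega \to \Sph^k$ be a stable stationary harmonic map.
\begin{enumerate}
\item[(a)] Near each point of its top-dimensional part $\sing_* u$, the whole set $\sing u$ is an $(n-k-1)$-dimensional topological manifold of class $C^{0,\gamma}$. In particular, it is such a manifold outside a relatively closed set of dimension at most $n-k-2$.
\item[(b)] If $n = k+2$, every point $p \in \sing u$ is either isolated or has a neighborhood in $\sing u$ formed by an even number of arcs, which end at $p$ and are otherwise disjoint.
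\end{enumerate}
\end{cor}

We do not obtain the classification for $k = 6$. We also do not decide whether the isolated points allowed in Theorem~\ref{thm:no-crossing} occur.

\subsection*{An outline}

Section~\ref{sec:prelim} collects the results we quote and writes stability and stationarity of a cone in terms of its restriction to the unit sphere.

Theorem~\ref{thm:rays} is proved in Section~\ref{sec:rays}. The hedgehog into $\Sph^3$ is only just stable, so each singular ray nearly saturates a Hardy inequality. We test stability with the square root of a sum of Green functions, one for each ray. This bounds the entropy of the sum, and the bound fails for every configuration of four rays.

Theorem~\ref{thm:classification} is proved in Section~\ref{sec:classification}. The starting point is the method of Li \cite{Li1}, who excluded cones from $\R^{m+1}$ into $\Sph^k$ with $m < k$ and $m \le 5$. The test fields $\eta_a$, the expansion in spherical harmonics and the pairing with the derivatives $\partial_i \varphi$ all appear in his work. For $m = k$ there is a non-constant cone, so every estimate has to be exact for it. We achieve this by weighting each direction separately. For $k=5$ we also need a quadratic weight on the domain, whose effect is computed from stationarity.

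Sections~\ref{sec:flatness} and \ref{sec:regularity} pass from tangent maps to the singular set by means of Reifenberg's theorem. This part follows the scheme of \cite{HL,Mis}. Section~\ref{sec:additional} records two further consequences and the questions left open.

\section{Preliminaries}
\label{sec:prelim}

\subsection*{Regularity of stable stationary maps}

Let $k \ge 3$. A map $u \in W^{1,2}_{\loc}(\Omega,\Sph^k)$ is \emph{stable stationary} if it solves $-\Delta u = |\nabla u|^2 u$ weakly and satisfies
\begin{equation*}
\int |\nabla u|^2 \dv X = 2 \int \sum_{i,j} (\partial_i u \cdot \partial_j u)\, \partial_i X_j ,
\qquad
\int |\nabla u|^2 |V|^2 \le \int |\nabla V|^2
\end{equation*}
for all $X \in C_c^\infty(\Omega,\R^n)$ and all compactly supported $V \in W^{1,2} \cap L^\infty(\Omega,\R^{k+1})$ with $V \cdot u = 0$. Energy minimizers have these properties.

The fields $\xi_i = e_i - u_i u$, $i = 1,\dots,k+1$, satisfy
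\begin{equation}
\label{eq:pointwise}
\sum_i |\xi_i|^2 = k, \qquad \sum_i |\nabla (f\xi_i)|^2 = k|\nabla f|^2 + 2 f^2 |\nabla u|^2
\end{equation}
for any function $f$. Hence $(k-2)\int f^2|\nabla u|^2 \le k \int |\nabla f|^2$ for $f \in C_c^\infty(\Omega)$, and the energy is locally bounded independently of $u$. We use the following known facts.

\begin{enumerate}
\item[(R1)] The quantity $\theta_u(x,r) = r^{2-n}\int_{\B_r(x)} |\nabla u|^2$ is non-decreasing in $r$. It is constant only if $u$ is homogeneous about $x$. Its limit as $r \to 0$ is the density $\theta_u(x,0)$.
\item[(R2)] If $\theta_u(x,2r)$ is small, then $u$ is smooth in $\B_r(x)$, with estimates \cite{Eva,Bet}.
\item[(R3)] Every sequence of stable stationary maps $\Omega \to \Sph^k$ has a subsequence converging in $W^{1,2}_{\loc}$ to a stable stationary map \cite{HW,LW}. By (R1) and (R2), the density is upper semicontinuous jointly in the map and the point, and the convergence is smooth away from the singular set of the limit.
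\item[(R4)] If $k \in \{3,4,5\}$, then $\dim_H \sing u \le n-k-1$, and $u$ is smooth when $n \le k$ \cite[Theorem~1]{LW}.
\end{enumerate}

\subsection*{Tangent maps}

A tangent map of $u$ at $x$ is a limit of maps $u(x + r_j\,\cdot)$ with $r_j \to 0$. It is a stable cone, and it is non-constant exactly when $x \in \sing u$.

Let $\varphi \colon \R^{m+1} \to \Sph^k$ be a stable cone. We identify functions on $\Sph^m$ with their $0$-homogeneous extensions, and $\partial_p$ denotes the derivative of the extension in the direction $p$. Separation of variables and the sharp Hardy inequality on the half-line give, as in \cite{SU84},
\begin{equation}
\label{eq:Q}
Q(V) := \int_{\Sph^m} |\nabla V|^2 + \big(\mu - |\nabla \varphi|^2\big)|V|^2 \ge 0,
\qquad \mu = \frac{(m-1)^2}{4},
\end{equation}
for all $V \in W^{1,2} \cap L^\infty(\Sph^m,\R^{k+1})$ with $V \cdot \varphi = 0$. We write $Q(\cdot,\cdot)$ for the associated bilinear form. By \eqref{eq:pointwise},
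\begin{equation}
\label{eq:scalar}
\sum_i Q(f\xi_i) = \int_{\Sph^m} k|\nabla f|^2 + k\mu f^2 - (k-2) f^2 |\nabla \varphi|^2 \ge 0 .
\end{equation}
Truncation shows that this inequality holds for all $f \in W^{1,2}(\Sph^m)$.

The restriction of $\varphi$ to $\Sph^m$ is stationary, as one sees by using variations tangent to the spheres $\partial \B_r$. Fix $p \in \Sph^m$ and write $s = p \cdot x$. For a Lipschitz function $g$, the field $X = g(s)\nabla s$ on $\Sph^m$ has $\nabla X = g'\, \nabla s \otimes \nabla s - s g\, \mathrm{Id}$. Therefore
\begin{equation}
\label{eq:stationary}
\int_{\Sph^m} |\nabla \varphi|^2 \big( (1-s^2) g'(s) - (m-2)\, s\, g(s) \big) = 2 \int_{\Sph^m} g'(s)\, |\partial_p \varphi|^2 .
\end{equation}

\subsection*{Top-dimensional part of the singular set}

From now on $k \in \{3,4,5\}$ and $\ell = n-k-1$. For the facts in this paragraph see \cite[Ch.~3]{Sim96}; their proofs use only (R1)--(R3). The density of a stable cone $\varphi$ on $\R^n$ is largest at the origin. The set $S(\varphi)$ where this maximum is attained is a linear subspace, and $\varphi$ is invariant under translations along it. The singular points of $u$ at which every tangent map has $\dim S(\varphi) \le j$ form a set of dimension at most $j$.

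The restriction of $\varphi$ to $S(\varphi)^\perp$ is again a stable cone, as one checks with slowly varying cut-off functions along $S(\varphi)$. By (R4), a non-constant $\varphi$ therefore has $\dim S(\varphi) \le \ell$. We let $\sing_* u$ be the set of singular points at which some tangent map has $\dim S(\varphi) = \ell$. For $\ell \ge 1$ we get
\begin{equation}
\label{eq:lower-strata}
\dim_H (\sing u \setminus \sing_* u) \le \ell - 1 .
\end{equation}

Let $\cC$ be the compact family of maps obtained from \eqref{eq:hedgehog} by orthogonal transformations of the domain and the target, and let $\Theta$ be their common density at the origin. Theorem~\ref{thm:classification} says that the stable cones with $\dim S(\varphi) = \ell$ are the members of $\cC$. The next lemma uses this theorem and plays no part in its proof. Section~\ref{sec:rays} needs only Nakajima's case $k=3$.

\begin{lem}
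\label{lem:link}
Let $\varphi \colon \R^{k+2} \to \Sph^k$ be a stable cone. At each singular point $p \ne 0$, every tangent map of $\varphi$ belongs to $\cC$ and is singular exactly along $\R p$. The number of singular rays of $\varphi$ is finite and even.
\end{lem}

\begin{proof}
By homogeneity, a tangent map at $p$ is invariant along $\R p$. It is non-constant, so it belongs to $\cC$.

Suppose that singular points $p_j \ne p$ on the unit sphere converge to $p$. Blowing up at $p$ with radii $|p_j - p|$ would give a tangent map with a singular point outside $\R p$. So there are finitely many singular points on the unit sphere. By smooth convergence away from $\R p$, the restriction of $\varphi$ to that sphere has local degree $\pm 1$ at each of them. These degrees add up to zero by Stokes' theorem.
\end{proof}

\section{Counting the singular rays}
\label{sec:rays}

In this section $\varphi \colon \R^5 \to \Sph^3$ is a stable cone, regarded as a map on $\Sph^4$. We use the measure $\sigma = \cH^4/\cH^3(\Sph^3)$ on $\Sph^4$, for which
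\begin{equation}
\label{eq:slicing}
\int h(p \cdot x) \dd\sigma(x) = \int_{-1}^1 h(s)(1-s^2) \dd s, \qquad p \in \Sph^4 .
\end{equation}

The first lemma is a form of the monotonicity formula. It says that around a singular point, $\varphi$ has at least as much energy as the hedgehog, for which $|\nabla \varphi|^2 = 3/(1-s^2)$.

\begin{lem}
\label{lem:caps}
Let $p \in \Sph^4$ be a singular point of $\varphi$. If $h \colon [-1,1) \to [0,\infty)$ is non-decreasing, then
\[
\int h(p\cdot x)\, |\nabla \varphi|^2 \dd\sigma \ge 3 \int_{-1}^1 h(s) \dd s .
\]
\end{lem}

\begin{proof}
Lemma~\ref{lem:link}, strong convergence of blow-ups and homogeneity give
\[
r^{-2} \int_{p^\perp \cap \B_r} |\nabla_y \varphi(p+y)|^2 \dd y \longrightarrow \int_{\B_1^4} \frac{3}{|y|^2} \dd y = \frac32\, \cH^3(\Sph^3)
\quad \text{as } r \to 0.
\]
The cap $\{s > b\}$ is the central projection of such a disc, with $r^2 = (2+o(1))(1-b)$. Hence
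\begin{equation}
\label{eq:small-cap}
\int_{\{s > b\}} |\nabla \varphi|^2 \dd\sigma = (3+o(1))(1-b) \quad \text{as } b \to 1 .
\end{equation}

Given $-1 < a < b < 1$, let $g(s) = (s-a)/(1-s^2)$ on $[a,b]$, and extend $g$ continuously by constants. This function is non-decreasing, and $(1-s^2)g' - 2sg = 1$ on $(a,b)$. By \eqref{eq:stationary} with $m=4$,
\[
\int_{\{a<s<b\}} |\nabla \varphi|^2 \dd\sigma \ge \frac{2(b-a)}{1-b^2} \int_{\{s>b\}} s\, |\nabla \varphi|^2 \dd\sigma .
\]
By \eqref{eq:small-cap}, the right-hand side tends to $3(1-a)$ as $b \to 1$. This proves the claim for the indicator function of $(a,1)$. The general case follows by integrating over the superlevel sets of $h$.
\end{proof}

The functions $h_j$ below are multiples of the Green function of the conformal Laplacian $-\Delta + 2$ on $\Sph^4$.

\begin{prop}[Entropy inequality]
\label{prop:entropy}
Let $p_1,\dots,p_J \in \Sph^4$ be distinct singular points of $\varphi$, not necessarily all of them. Put
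\[
h_j(x) = \frac{1}{1 - p_j \cdot x}, \qquad F = h_1 + \dots + h_J .
\]
Then
\[
\sum_{j=1}^J \int h_j \log \frac{F}{h_j} \dd\sigma \le 2J .
\]
\end{prop}

\begin{proof}
For $0 < \beta < 1$ let $f_j = h_j^{\beta/2}$ and $f = (f_1^2 + \dots + f_J^2)^{1/2}$. These functions belong to $W^{1,2}(\Sph^4)$. By the Cauchy--Schwarz inequality,
\[
K_\beta := \sum_j |\nabla f_j|^2 - |\nabla f|^2 \ge 0 \quad \text{pointwise.}
\]
Lemma~\ref{lem:caps} at each $p_j$, followed by \eqref{eq:scalar} with $k=3$ and $\mu = 9/4$, gives
\[
J \int_{-1}^1 (1-s)^{-\beta} \dd s
\le \frac13 \int f^2 |\nabla \varphi|^2 \dd\sigma
\le \int \Big( |\nabla f|^2 + \frac94 f^2 \Big) \dd\sigma .
\]
With $s = p_j \cdot x$ we have $|\nabla f_j|^2 = \frac{\beta^2}{4}(1-s)^{-\beta-2}(1-s^2)$. So \eqref{eq:slicing} yields
\begin{align*}
\frac1J \int K_\beta \dd\sigma
&\le \int_{-1}^1 (1-s)^{-\beta} \Big( \frac{\beta^2}{4}(1+s)^2 + \frac94 (1-s^2) - 1 \Big) \dd s \\
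&= -(1+\beta)\, 2^{1-\beta} + \int_{-1}^1 (1-s)^{1-\beta} \Big( \frac94 (1+s) - \frac{\beta^2}{4}(3+s) \Big) \dd s .
\end{align*}
As $\beta \to 1$, the right-hand side tends to $-2 + \frac92 - \frac32 = 1$. By Fatou's lemma, $\int K_1 \dd\sigma \le J$, where
\[
K_1 = \sum_j \frac{|\nabla h_j|^2}{4h_j} - \frac{|\nabla F|^2}{4F}
= -\frac14 \sum_j \nabla h_j \cdot \nabla \log \frac{F}{h_j} .
\]

On functions of $s$, the Laplacian of $\Sph^4$ is $(1-s^2)\partial_s^2 - 4s\,\partial_s$. Hence $\Delta h_j = 2h_j$ away from $p_j$. We integrate by parts outside the balls of radius $r$ around the points $p_i$, whose boundaries have area $O(r^3)$. Near $p_j$ we have $|\nabla h_j| = O(r^{-3})$ and $\log(F/h_j) = O(r^2)$. Near $p_i$ with $i \ne j$ we have $|\nabla h_j| = O(1)$ and $\log (F/h_j) = O(|\log r|)$. So all boundary terms vanish as $r \to 0$, and
\[
\frac12 \sum_j \int h_j \log \frac{F}{h_j} \dd\sigma = \int K_1 \dd\sigma \le J . \qedhere
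\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rays}]
By Lemma~\ref{lem:link}, it suffices to show that $\varphi$ cannot have four distinct singular points $p_1,\dots,p_4$ on $\Sph^4$. Suppose that it does. By \eqref{eq:slicing},
\[
\int h_j \log h_j \dd\sigma = -\int_{-1}^1 (1+s)\log(1-s) \dd s = 3 - 2\log 2 .
\]
Proposition~\ref{prop:entropy} with $J=4$ therefore reads
\begin{equation}
\label{eq:entropy-four}
\int F \log F \dd\sigma \le 20 - 8\log 2 .
\end{equation}

Four vectors in $\R^5$ lie in a hyperplane, say $\{x_5 = 0\}$. For $0 < |z| < 1$, write the points of $\Sph^4$ at height $z$ as $x = (\sqrt{1-z^2}\,\omega, z)$ with $\omega \in \Sph^3$. Then
\[
1 - p_j \cdot x = \frac{1+|z|}{2}\, |\omega - \varrho\, p_j|^2,
\qquad \varrho = \Big( \frac{1-|z|}{1+|z|} \Big)^{1/2} < 1 .
\]
The average of $|\omega - y|^{-2}$ over $\omega \in \Sph^3$ is a radial harmonic function of $y \in \B_1^4$, so it equals $1$. Thus the average of $F$ at height $z$ is $8/(1+|z|)$, wherever the four points lie in the hyperplane.

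Apply Jensen's inequality at each height. The averages are bounded while $F$ is not, so the inequality is strict on a set of heights of positive measure. Using $\int_0^1 (1-z)\log(1+z) \dd z = 2\log 2 - \frac54$, we obtain
\[
\int F \log F \dd\sigma > 16 \int_0^1 (1-z) \log \frac{8}{1+z} \dd z = 20 - 8 \log 2 .
\]
This contradicts \eqref{eq:entropy-four}.
\end{proof}

\section{Tangent maps in the first singular dimension}
\label{sec:classification}

Here we prove Theorem~\ref{thm:classification}. Let $\varphi \colon \R^{k+1} \to \Sph^k$ be a non-constant stable cone. By (R4) it has no singular rays, so it is a smooth harmonic map on $\Sph^k$. In this section all integrals, including those in $Q$, in $\langle\cdot,\cdot\rangle$ and in the $L^2$ norm $\|\cdot\|$, refer to the uniform probability measure on $\Sph^k$. Put
\[
N = k+1, \qquad \mu = \frac{(k-1)^2}{4}, \qquad \nu = \mu - (k-2) = \frac{(k-3)^2}{4} .
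\]

\subsection*{Expansion and test fields}

Let $c = \int \varphi$ and $\tau = (1-|c|^2)^{1/2} \in (0,1]$. Write
\[
\varphi = c + \tau w, \qquad w = \Lambda x + \psi ,
\]
where $\Lambda$ is a matrix and $\psi$ contains only spherical harmonics of degree at least two. Then $\|w\| = 1$. After orthogonal changes of coordinates in the domain and the target, $\Lambda = \operatorname{diag}(l_1,\dots,l_N)$ with $l_i \ge 0$. Define
\[
E = \|\nabla w\|^2, \qquad D = E - k, \qquad \delta = \|\psi\|^2 ,
\]
and let $\delta_3$ be the squared norm of the degree three part of $\psi$. The first non-zero eigenvalues of $\Sph^k$ are $k$, $2k+2$ and $3k+6$. Therefore
\begin{equation}
\label{eq:poincare}
\sum_i l_i^2 = N(1-\delta),
\qquad
D = \|\nabla \psi\|^2 - k\delta \ge (k+2)\delta + (k+4)\delta_3 .
\end{equation}

\emph{It suffices to prove that $D = 0$.} In that case $\psi = 0$, and the harmonic map equation becomes $k(\varphi - c) = |\nabla \varphi|^2 \varphi$. If $c \ne 0$, then $\varphi$ is everywhere parallel to $c$, hence constant. So $c = 0$ and $\varphi = \Lambda x$, and $|\varphi| = 1$ forces $\Lambda$ to be orthogonal.

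For a unit vector $a \in \R^N$ put $w_a = a \cdot w$ and, following \cite{Li1},
\[
\xi_a = a - (a\cdot\varphi)\varphi, \qquad
T_a = (c \cdot \varphi)a - (a \cdot \varphi)c, \qquad
\eta_a = \xi_a - T_a .
\]
The index $i$ stands for $a = e_i$. For every smooth $V$ with $V \cdot \varphi = 0$,
\begin{equation}
\label{eq:eigenfields}
Q(T_a,V) = \mu \langle T_a,V\rangle,
\qquad
Q(\partial_i w,V) = \nu \langle \partial_i w,V\rangle .
\end{equation}
The first identity holds because $T_a$ is a constant skew-symmetric matrix applied to $\varphi$. The second goes back to Xin \cite{Xin}. To see it, differentiate the equation in $\R^N$ and note that, on $\Sph^k$, the Euclidean Laplacian of a $(-1)$-homogeneous function is $\Delta_{\Sph^k} - (k-2)$.

Since $\mu \ne \nu$, we have $\langle T_a, \partial_i w\rangle = 0$. The formula $\int \partial_i f = k \int x_i f$ then gives
\begin{equation}
\label{eq:b}
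b_i := \langle \eta_i, \partial_i w \rangle = \int \partial_i w_i = \frac kN\, l_i .
\end{equation}

The inequalities in the next lemma are from \cite{Li1}. We set $M = 1 - \|w_{c/|c|}\|^2 \ge 0$ if $c \ne 0$, and $M = 1$ if $c = 0$.

\begin{lem}
\label{lem:eta}
Let $q_a = \mu(1 - \|w_a\|^2) - E + 3\|\nabla w_a\|^2$. Then
\[
\|\eta_a\|^2 \le 1 - \|w_a\|^2, \qquad 0 \le Q(\eta_a) \le q_a ,
\]
and
\begin{equation}
\label{eq:sum-eta}
\sum_i Q(\eta_i) = \tau^2\big(k\nu - (k-2)D\big) - \mu(k-1)\tau^2|c|^2 M .
\end{equation}
\end{lem}

\begin{proof}
Write $\varphi_a = a \cdot \varphi$. We have $|\xi_a|^2 = 1 - \varphi_a^2$ and $|\nabla \xi_a|^2 = |\nabla \varphi_a|^2 + \varphi_a^2|\nabla \varphi|^2$. The harmonic map equation gives $\int \varphi_a^2 |\nabla \varphi|^2 = \|\nabla \varphi_a\|^2$. Together with \eqref{eq:eigenfields}, this yields
\[
Q(\eta_a) = \tau^2\big(3\|\nabla w_a\|^2 - E\big) + \mu\|\eta_a\|^2 .
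\]
Next, $\langle \xi_a,T_a\rangle = |c|^2 - (a\cdot c)^2$, and this number bounds $|T_a|^2$ pointwise. Hence $\|\eta_a\|^2 \le \tau^2(1-\|w_a\|^2)$ and $0 \le Q(\eta_a) \le \tau^2 q_a \le q_a$.

Finally, $\sum_i |T_i|^2 = |c|^2 + (k-1)(c\cdot\varphi)^2$ and $\int (c \cdot \varphi)^2 = |c|^2(1 - \tau^2 M)$. So $\sum_i \|\eta_i\|^2 = k\tau^2 - (k-1)\tau^2|c|^2M$, which gives \eqref{eq:sum-eta}.
\end{proof}

For $k=3$ we have $\nu = 0$, and \eqref{eq:sum-eta} already gives $D = 0$. From now on $k \in \{4,5\}$.

\subsection*{Weighting the directions}

We compare $\eta_i$ with a multiple $P_i\,\partial_i w$. Define
\begin{gather*}
\Gamma_i = \|\partial_i w\|^2, \qquad t_i = \frac EN - \Gamma_i, \qquad \widehat\Gamma_i = \max\Big(\Gamma_i, \frac EN\Big), \\
P_i = b_i/\widehat\Gamma_i, \qquad z_i = 1 - P_i l_i, \qquad \pi_i = 2P_ib_i - P_i^2\Gamma_i .
\end{gather*}
For the identity map, $P_i = 1$, $t_i = z_i = 0$ and $\eta_i = P_i\,\partial_i w$. In general $\sum_i t_i = 0$ and $\pi_i \ge P_i b_i \ge 0$. By \eqref{eq:eigenfields} and \eqref{eq:b},
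\begin{equation}
\label{eq:projected}
0 \le Q(\eta_i - P_i\,\partial_i w) = Q(\eta_i) - \nu \pi_i .
\end{equation}
We also put
\[
\Pi = \sum_i \pi_i, \qquad C = \sum_i z_i t_i, \qquad Z = \sum_{i \,:\, t_i > 0} z_i .
\]

\begin{lem}
\label{lem:directions}
The numbers $P_i$ and $z_i$ lie in $[0,1]$. Moreover,
\begin{gather}
\label{eq:Pi}
E\,\Pi = k^2(1-\delta) - kC, \\
\label{eq:Pi-upper}
0 \le \nu\,\Pi \le k\nu - (k-2)D, \\
\label{eq:Z}
(E - \mu) Z \le \Big( 3 + \frac{3k-\mu}{k+2} \Big) D .
\end{gather}
\end{lem}

\begin{proof}
The Cauchy--Schwarz inequality and Lemma~\ref{lem:eta} give $b_i^2 \le \widehat\Gamma_i(1 - l_i^2/N)$, that is, $kP_il_i + l_i^2 \le N$. Since $\widehat\Gamma_i \ge k/N$, we also have $P_i \le l_i$. Hence $P_i^2 \le P_il_i \le 1$.

For either sign of $t_i$, the definitions give
\[
\frac EN\, \pi_i = b_i^2 + P_ib_it_i = b_i^2 + \frac kN (1-z_i)t_i .
\]
Summing over $i$ proves \eqref{eq:Pi}. Summing \eqref{eq:projected} and using \eqref{eq:sum-eta} proves \eqref{eq:Pi-upper}.

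For \eqref{eq:Z}, let $y_i = 3\|\nabla \psi_i\|^2 - \mu\|\psi_i\|^2 \ge 0$. By \eqref{eq:projected} and Lemma~\ref{lem:eta},
\[
\mu - E + \frac{3k-\mu}{N}\, l_i^2 + y_i = q_i \ge \nu\pi_i \ge \frac{\nu k}{N}(1-z_i) .
\]
Suppose that $t_i > 0$. Then $l_i^2 = \frac Ek(1-z_i)$. Since $3k - \mu - \nu k = N(k-\mu)$, we get
\[
y_i \ge E - \mu - (1-z_i)\Big( k - \mu + \frac{3k-\mu}{kN}\,D \Big) \ge (E-\mu)z_i .
\]
It remains to note that $\sum_i y_i = 3D + (3k-\mu)\delta$ and to use \eqref{eq:poincare}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classification} for $k=4$]
Here $\mu = \frac94$, $\nu = \frac14$ and $\delta \le D/6$. By \eqref{eq:Pi-upper}, $D \le \frac12$ and $\Pi \le 4 - 8D$. Then \eqref{eq:Pi} gives
\[
4C \ge 16 - \tfrac83 D - (4+D)(4-8D) \ge 25D .
\]
On the other hand, $t_i \le E/5 < 1$, so \eqref{eq:Z} gives $C \le Z \le \frac{37}{14}D$. Hence $D = 0$.
\end{proof}

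\subsection*{The five-dimensional sphere}

Now let $k=5$, so that $N = 6$, $\mu = 4$ and $\nu = 1$. By \eqref{eq:poincare}, \eqref{eq:Pi-upper} and \eqref{eq:Z},
\begin{equation}
\label{eq:five}
7\delta + 9\delta_3 \le D \le \frac53, \qquad \Pi \le 5 - 3D, \qquad Z \le \frac{32D}{7(1+D)} .
\end{equation}
These bounds alone do not control $C$ well enough. The additional information comes from stationarity. Taking $p = e_i$ and $g(s) = s$ in \eqref{eq:stationary}, we find $2\Gamma_i = E - 4\int x_i^2|\nabla w|^2$. Thus
\begin{equation}
\label{eq:moments}
\widehat\Gamma_i \le \frac E2, \qquad \int x_i^2\,|\nabla w|^2 = \frac E6 + \frac{t_i}{2} .
\end{equation}
So if the vector $t = (t_1,\dots,t_6)$ is non-zero, the energy is unevenly distributed on the sphere. We exploit this with a weight that is larger where there is more energy.

\begin{lem}
\label{lem:five}
We have $M \ge \frac5{11}$ and $C \le \min(3D,\frac32)^{1/2}\,|t|$.
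\end{lem}

\begin{proof}
For the first claim we may assume $c \ne 0$. Let $a$ run through an orthonormal basis of $c^\perp$. Then $\sum_a \|w_a\|^2 = M$. The Poincar\'e inequality for $w_{c/|c|}$ gives $\sum_a \|\nabla w_a\|^2 \le E - 5(1-M)$. Therefore $0 \le \sum_a q_a \le 11M - 5 - 2D$.

For the second claim, let $\zeta_i = z_i$ if $t_i > 0$ and $\zeta_i = 0$ otherwise. Since $\sum_i t_i = 0$,
\[
C \le \sum_i \Big(\zeta_i - \frac Z6\Big)t_i \le W^{1/2}|t|,
\qquad W := \sum_i \zeta_i^2 - \frac{Z^2}{6} .
\]
We have $\sum_i \zeta_i^2 \le \min(Z,Z^2)$. This gives both $W \le Z - Z^2/6 \le \frac32$ and $W \le \frac56\min(Z,Z^2)$. If $D \ge \frac7{25}$, then \eqref{eq:five} yields $Z \le \frac{25}{7}D$. If $D \le \frac7{25}$, it yields $Z^2 \le \frac{25}7 D$, because $D/(1+D)^2$ is increasing on $[0,1]$. In both cases $W \le \frac{125}{42}D \le 3D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classification} for $k=5$]
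Suppose that $D > 0$. Define $G$ by
\begin{equation}
\label{eq:G}
EG = 25(1-\delta) - E(5-3D) = 10D + 3D^2 - 25\delta \ge \frac{45}{7}D + \frac{225}{7}\delta_3 ,
\end{equation}
where the inequality follows from \eqref{eq:five}. By \eqref{eq:Pi},
\begin{equation}
\label{eq:Pi-G}
5 - 3D - \frac{5C}{E} = \Pi - G .
\end{equation}
In particular $5C \ge EG > 0$, so $t \ne 0$. Let
\[
Y = \lambda \sum_i t_i x_i^2, \qquad \lambda = \frac{5C}{3E|t|^2}, \qquad \rho = \|Y\|, \qquad H = E\rho .
\]
The function $Y$ is a spherical harmonic of degree two. From $\int x_i^4 = \frac3{48}$ and $\int x_i^2x_j^2 = \frac1{48}$ for $i \ne j$, and from \eqref{eq:moments}, we get
\[
\int Yx_i^2 = \frac{\lambda t_i}{24}, \qquad
\rho^2 = \frac{\lambda^2|t|^2}{24}, \qquad
\|\nabla Y\|^2 = 12\rho^2, \qquad
\int Y|\nabla w|^2 = \frac{5C}{6E} .
\]
Lemma~\ref{lem:five} then gives
\begin{equation}
\label{eq:H}
H^2 = \frac{25\,C^2}{216\,|t|^2} \le \min\Big( \frac{25}{72}D, \frac{25}{144} \Big).
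\end{equation}

We test stability with the fields $V_i = (\eta_i - P_i\,\partial_i w) + Y\xi_i$, and estimate the terms of $\sum_i Q(V_i)$ that contain $Y$. By the identity in \eqref{eq:scalar} and its polarization,
\[
\sum_i Q(Y\xi_i) \le 80\rho^2,
\qquad
2\sum_i Q(\xi_i,Y\xi_i) = -6\tau^2\int Y|\nabla w|^2 = -\tau^2\,\frac{5C}{E} .
\]
Since $\sum_i T_i \cdot \xi_i = 5\,c\cdot\varphi$, the first identity in \eqref{eq:eigenfields} gives
\[
-2\sum_i Q(T_i,Y\xi_i) = -40\tau\langle Y, c\cdot\psi\rangle
\le 40\tau|c|\sqrt\delta\,\rho
\le 16\tau^2|c|^2M + 55\delta\rho^2 ,
\]
where we used $M \ge \frac5{11}$. On the sphere, $\partial_i x_i = 1 - x_i^2$ and $\partial_iY = 2\lambda t_ix_i - 2x_iY$. Integrating by parts in the term with $\psi$, we find
\[
\int Y\partial_i w_i = -\frac{\lambda t_il_i}{24} + 7\int \psi_i\, x_iY .
\]
Only the degree three part of $\psi$ contributes to the last integral. Also $\sum_i P_il_it_i = -C < 0$ and $P_i \le 1$. So the second identity in \eqref{eq:eigenfields} gives
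\[
-2\sum_i P_i\,Q(\partial_i w,Y\xi_i) = -\frac{\lambda C}{12} - 14\sum_i P_i\int \psi_i\,x_iY \le 14\sqrt{\delta_3}\,\rho .
\]

Adding these estimates to \eqref{eq:sum-eta} and \eqref{eq:projected}, we arrive at
\[
0 \le \sum_i Q(V_i) \le \tau^2\Big(5 - 3D - \frac{5C}{E}\Big) - \Pi + (80+55\delta)\rho^2 + 14\sqrt{\delta_3}\,\rho .
\]
Now use \eqref{eq:Pi-G} and $80 + 55\delta \le 16E$, and multiply by $E$. The result is
\begin{equation}
\label{eq:final}
(1-\tau^2)\,E\,\Pi + \tau^2\,EG \le 16H^2 + 14\sqrt{\delta_3}\,H .
\end{equation}

We claim that the right-hand side is smaller than both $EG$ and $E\,\Pi$. By \eqref{eq:H} and \eqref{eq:G}, it is at most
\[
18H^2 + \frac{49}{2}\delta_3 \le \frac{25}{4}D + \frac{49}{2}\delta_3 < EG .
\]
Since $H \le \frac5{12}$ and $\delta_3 \le D/16 < \frac19$, it is also at most $\frac{25}9 + \frac{35}{18} < 5$. On the other hand, \eqref{eq:moments} and $\delta \le \frac5{21}$ give
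\[
E\,\Pi \ge E\sum_i \frac{b_i^2}{\widehat\Gamma_i} \ge 2\sum_i b_i^2 = \frac{25}{3}(1-\delta) > 6 .
\]
This proves the claim, which contradicts \eqref{eq:final}. Hence $D = 0$.
\end{proof}

\section{Flatness and Reifenberg's theorem}
\label{sec:flatness}

In this section and the next, $\ell = n-k-1 \ge 1$. We write $\B_r(A)$ for the $r$-neighborhood of a set $A$.

\begin{df}
A set $A \subseteq \R^n$ is \emph{$\varepsilon$-flat} in $\B_r(x)$ if there is an $\ell$-dimensional affine plane $L$ through $x$ with
\[
A \cap \B_r(x) \subseteq \B_{\varepsilon r}(L)
\quad\text{and}\quad
L \cap \B_r(x) \subseteq \B_{\varepsilon r}(A).
\]
\end{df}

We use Reifenberg's theorem \cite{Rei} in the form given in \cite[Theorem~1.1]{DT}.

\begin{thm}
\label{thm:Reifenberg}
For each $0 < \gamma < 1$ there is $\varepsilon(n,\gamma) > 0$ with the following property. Let $A \ni 0$ be closed and $\varepsilon$-flat in $\B_r(x)$ for all $x \in A \cap \B_{10}$ and $0 < r \le 10$. Let $L$ be an approximating plane for the ball $\B_{10}$. Then there is a homeomorphism $\Phi$ of $\R^n$ such that $\Phi$ and $\Phi^{-1}$ are locally of class $C^{0,\gamma}$,
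\[
|\Phi(x) - x| \le \tfrac1{60} \ \text{ for all } x,
\qquad\text{and}\qquad
A \cap \B_1 = \Phi(L) \cap \B_1 .
\]
\end{thm}

The flatness of a map will be measured by
\[
d_u(x,r) = \min_{\Psi \in \cC} \|u(x+r\,\cdot) - \Psi\|_{L^2(\B_1)} ,
\]
which is continuous in $x$, in $r > 0$ and in $u \in L^2$. We write $\sing_{\ge\Theta}u$ for the closed set of points of density at least $\Theta$. By Theorem~\ref{thm:classification}, every point of $\sing_* u$ has density $\Theta$.

\section{Regularity of the singular set}
\label{sec:regularity}

All maps in this section are stable stationary maps into $\Sph^k$, with $k \in \{3,4,5\}$.

\subsection*{Absence of gaps}

\begin{lem}
\label{lem:no-gaps}
For each $0 < \varepsilon < \frac14$ there is $\alpha(\varepsilon) > 0$ with the following property. If $\|u - \Psi\|_{L^2(\B_1)} \le \alpha(\varepsilon)$ for some $\Psi \in \cC$, and $L = S(\Psi)$, then
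\[
\sing u \cap \B_{1/2} \subseteq \B_\varepsilon(L)
\quad\text{and}\quad
L \cap \B_{1/2} \subseteq \B_\varepsilon(\sing_{\ge\Theta}u).
\]
\end{lem}

\begin{proof}
By (R3), if $\alpha$ is small, then $u$ is smooth and uniformly close to $\Psi$ on $\B_{7/8} \setminus \B_{\varepsilon/4}(L)$. This gives the first inclusion.

For $y \in L \cap \B_{1/2}$, consider the disc of radius $\varepsilon/2$ about $y$ in $y + L^\perp$. The map $u$ has degree $\pm1$ on its boundary, so the disc contains a singular point. By \eqref{eq:lower-strata}, for almost every $y$ this point belongs to $\sing_* u$. The second inclusion follows.
\end{proof}

\subsection*{Flatness at all small scales}

\begin{prop}
\label{prop:all-scales}
Let $u_j \to u$ in $W^{1,2}_{\loc}$ near a point $p \in \sing_* u$. If $x_j \in \sing u_j$, $x_j \to p$ and $r_j \to 0$, then $d_{u_j}(x_j,r_j) \to 0$.
\end{prop}

\begin{proof}
Since $\liminf_{r\to0} d_u(p,r) = 0$, a diagonal argument gives radii $\rho_j \to 0$ with $d_{u_j}(x_j,\rho_j) \to 0$.

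Assume first that $x_j \in \sing_{\ge\Theta}u_j$. Take any radii $s_j \to 0$ and any subsequential limit $\varphi$ of $u_j(x_j + s_j\,\cdot)$. By monotonicity,
\[
\Theta \le \theta_\varphi(0,R) \le \theta_u(p,r) \quad \text{for all } R > 0 \text{ and all small } r > 0.
\]
Letting $r \to 0$, we see that $\varphi$ is a cone of density $\Theta$. In particular $S(\varphi) = \sing_{\ge\Theta}\varphi$. If $d_\varphi(0,1) \le \alpha_0 := \alpha(\frac1{10})$, then Lemma~\ref{lem:no-gaps} forces $\dim S(\varphi) \ge \ell$, and so $\varphi \in \cC$.

It follows that $d_{u_j}(x_j,s_j)$ has no accumulation point in $(0,\alpha_0]$, whatever the radii $s_j \to 0$. If $d_{u_j}(x_j,r_j)$ did not tend to zero, the intermediate value theorem would give radii between $r_j$ and $\rho_j$ that violate this.

It remains to show that $x_j \in \sing_{\ge\Theta}u_j$ for all large $j$. Otherwise, pass to a subsequence along which this fails, and let $y_j$ be a point of $\sing_{\ge\Theta}u_j$ nearest to $x_j$. Lemma~\ref{lem:no-gaps} in $\B_{\rho_j}(x_j)$ shows that $s_j = |x_j - y_j| \to 0$. By the case already treated, $d_{u_j}(y_j,4s_j) \to 0$. Now apply both inclusions of Lemma~\ref{lem:no-gaps} in $\B_{4s_j}(y_j)$, with $\varepsilon = \frac1{10}$. They give a point of $\sing_{\ge\Theta}u_j$ within $\frac45 s_j$ of $x_j$, contrary to the choice of $y_j$.
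\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:structure}(a)]
Let $p \in \sing_* u$ and $\varepsilon = \varepsilon(n,\gamma)$. Apply Proposition~\ref{prop:all-scales} to the constant sequence $u_j = u$, and then Lemma~\ref{lem:no-gaps}. They show that $\sing u$ is $\varepsilon$-flat in all sufficiently small balls centered at singular points near $p$. Theorem~\ref{thm:Reifenberg} gives the manifold structure near $p$. The points that have such a neighborhood form an open subset of $\sing u$, and its complement is estimated by \eqref{eq:lower-strata}.
\end{proof}

\subsection*{From singular rays to singular arcs}

\begin{prop}
\label{prop:arcs}
Let $n = k+2$ and $0 \in \sing u$. Suppose that some tangent map $\varphi$ of $u$ at $0$ has $J$ singular rays. Then a neighborhood of $0$ in $\sing u$ consists of $J$ arcs, which end at $0$ and are otherwise disjoint. If $J=0$, the point is isolated.
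\end{prop}

\begin{proof}
Let $A = \sing u$ and $\varepsilon = \frac1{10}\min(\varepsilon(n,\frac12),\frac1{100})$.

\emph{Step 1: local parametrizations.} There is $0 < \kappa < \frac1{100}$ such that $A$ is $\varepsilon$-flat in $\B_r(x)$ whenever $x \in A$, $0 < |x| \le \kappa$ and $r \le 100\kappa|x|$. Indeed, otherwise flatness fails in balls $\B_{r_j}(x_j)$ with $x_j \to 0$ and $r_j/|x_j| \to 0$. Along a subsequence, $u(|x_j|\,\cdot)$ converges to a tangent map $\varphi'$, and $x_j/|x_j|$ converges to a singular point of $\varphi'$. That point lies in $\sing_*\varphi'$ by Lemma~\ref{lem:link}. This contradicts Proposition~\ref{prop:all-scales} and Lemma~\ref{lem:no-gaps}. Decreasing $\kappa$, we may assume that the singular points $p_1,\dots,p_J$ of $\varphi$ on the unit sphere are more than $10\kappa$ apart.

Whenever $u(r_j\,\cdot)$ converges to a tangent map $\varphi'$, the sets $A/r_j$ converge to $\sing\varphi'$ locally in the Hausdorff sense. One inclusion follows from (R3), and the other from Lemmas~\ref{lem:link} and \ref{lem:no-gaps}. Since $\sing\varphi'$ is a cone,
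\[
\sup_{|t| \le 30} \dist\big((1+\kappa t)x, A\big) = o(|x|) \quad \text{as } A \ni x \to 0 .
\]
So for small $x \in A \setminus \{0\}$, the set $A$ is $10\varepsilon$-flat in $\B_{30\kappa|x|}(x)$ with respect to the radial line $\R x$. Apply Theorem~\ref{thm:Reifenberg} at the scale $3\kappa|x|$. We obtain $r_0 > 0$ and, for each $x \in A^* := A \cap \B_{r_0} \setminus \{0\}$, an injective continuous curve $\gamma_x \colon [-2,2] \to A$ with
\begin{equation}
\label{eq:charts}
|\gamma_x(t) - (1+\kappa t)x| \le \frac{\kappa|x|}{20},
\qquad
A \cap \B_{\kappa|x|}(x) \subseteq \gamma_x\big((-2,2)\big).
\end{equation}
In particular, $A^*$ is a one-dimensional manifold.

\emph{Step 2: joining the pieces.} Let $y = \gamma_x(\pm\frac12)$ belong to $A^*$. By \eqref{eq:charts}, $\gamma_y([-\frac14,\frac14])$ lies in the image of $\gamma_x$. Between the two ends of this piece, the distance from the origin grows by at least $\frac25\kappa|y|$. Going backwards along $\gamma_x$, it can grow by at most $\frac1{10}\kappa|x|$. Hence $\gamma_x$ and $\gamma_y$ run in the same direction.

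The points $x_0 = x$, $x_{i+1} = \gamma_{x_i}(-\frac12)$ therefore move monotonically along the component of $x$ in $A^*$. Their norms decrease at each step by a factor of at most $1 - \frac9{20}\kappa$, so the pieces between them form an arc ending at $0$. Using $+\frac12$ instead, we move in the opposite direction until we leave $\B_{r_0}$. Thus each component of $A^*$ is an arc from $0$ to $\partial\B_{r_0}$. The same estimates show that
\begin{equation}
\label{eq:one-pass}
\big||y| - |x|\big| < \tfrac14\kappa|x| \quad\Longrightarrow\quad |y - x| < \kappa|x|
\end{equation}
for $x$ and $y$ in the same component, because such a point $y$ must lie on $\gamma_x([-\frac12,\frac12])$.

\emph{Step 3: counting.} Choose a small $r$ for which $A/r$ is very close to $\sing\varphi$ in $\B_2$, and points $x^i \in A$ with $x^i/r$ very close to $p_i$. By \eqref{eq:one-pass}, these $J$ points lie in different components of $A^*$. Every component meets $\partial\B_r$, necessarily near some $x^i$, and then contains that point by \eqref{eq:charts}. So there are exactly $J$ components.
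\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:structure}(b) and Theorem \ref{thm:no-crossing}]
Part (b) of the corollary follows from Proposition~\ref{prop:arcs} and Lemma~\ref{lem:link}.

If $k=3$, then $J \in \{0,2\}$ by Theorem~\ref{thm:rays}. So each singular point is either isolated or has a neighborhood in $\sing u$ homeomorphic to an open interval. The points of each kind form an open subset of $\sing u$. The two subsets are complementary, so both are closed in $\Omega$.
\end{proof}

\section{Additional results}
\label{sec:additional}

Theorem~\ref{thm:rays} also restricts junctions in higher dimensions. It shows that a tangent map into $\Sph^3$ which is invariant along a plane of codimension five cannot have more than two singular sheets meeting along that plane.

\begin{cor}
Let $n \ge 6$ and let $u \colon \Omega \to \Sph^3$ be stable stationary. Outside a set of dimension at most $n-6$, each singular point of $u$ has a tangent map whose singular set is either an $(n-5)$-plane or the union of two $(n-4)$-dimensional half-planes with a common boundary.
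\end{cor}

\begin{proof}
Outside such a set, some tangent map is invariant along an $(n-5)$-plane. Apply Theorem~\ref{thm:rays} to its restriction to the orthogonal complement.
\end{proof}

In the first singular dimension, Theorem~\ref{thm:classification} determines the local degree.

\begin{cor}
Let $k \in \{4,5\}$ and $\Omega \subseteq \R^{k+1}$. Every singular point of a stable stationary map $u \colon \Omega \to \Sph^k$ is isolated and has degree $\pm1$.
\end{cor}

\begin{proof}
All tangent maps at a singular point have the form $Rx/|x|$, and by (R3) the blow-ups converge to them smoothly away from the origin.
\end{proof}

\begin{rem}
Our proof of Theorem~\ref{thm:classification} does not extend to $k=6$. In that case $E - \mu = D - \frac14$ need not be positive, and \eqref{eq:Z} loses its force. Theorem~\ref{thm:rays} leaves room for stable cones $\R^5 \to \Sph^3$ other than the hedgehog, with an isolated singularity or with two singular rays. We know of no such cone. If there is none, then the discrete set in Theorem~\ref{thm:no-crossing} is empty and $\sing u = \sing_* u$.
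\end{rem}

\end{document}
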